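\documentclass[11pt]{article}

\usepackage[a4paper,margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\He}{\mathsf{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\fl}[1]{\left\|#1\right\|_{\mathrm f}}
\newcommand{\inj}[1]{\left\|#1\right\|_{\mathrm{inj}}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
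\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{\bf Sharp Constants for the Mean Gauge\\
and the Mean Width in Isotropic Position}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K=-K$ be a convex body in $\R^n$ whose uniform probability measure
has identity covariance. We prove that
\[
 M(K)\leq(1+o(1))\sqrt{\frac{2\log n}{3n}}
 \qquad\text{and}\qquad
 M^*(K)\leq(1+o(1))\sqrt{n\log n}.
\]
Thus the cube asymptotically maximizes the mean gauge, and the
cross-polytope asymptotically maximizes the mean width. Without symmetry,
the regular simplex asymptotically maximizes both. These estimates were
known up to unspecified absolute factors. We deduce the sharp versions from
Gaussian tail bounds with optimal exponents. The main tool is an estimate,
with leading constant one, for the norm of a matrix-valued Gaussian
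polynomial. Together with stochastic localization and the
Kannan--Lov\'asz--Simonovits theorem, it reduces both problems to
inequalities for one-dimensional marginals.
\end{abstract}

\section{Introduction}

Let $K\subset\R^n$ be a convex body with the origin in its interior, with
gauge $\norm{x}_K=\inf\{t>0:x\in tK\}$ and support function
$h_K(u)=\sup_{x\in K}\ip xu$. Its mean gauge and mean width are the averages
\[
 M(K)=\int_{\Sph^{n-1}}\norm{\theta}_K\,d\sigma(\theta),
 \qquad
 M^*(K)=\int_{\Sph^{n-1}}h_K(\theta)\,d\sigma(\theta)
\]
with respect to the rotation-invariant probability measure $\sigma$. For a
standard Gaussian vector $G$ we have
\begin{equation}\label{eq:polar}
 \E\norm{G}_K=M(K)\,\E|G|,\qquad \E h_K(G)=M^*(K)\,\E|G|,\qquad
 \E|G|\sim\sqrt n.
\end{equation}

A probability measure is isotropic if it is centered and has covariance
$\Id_n$. We call $K$ isotropic if its uniform probability measure $\mu_K$
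is. We shall use the Kannan--Lov\'asz--Simonovits conjecture \cite{KLS},
which is now a theorem; see Bizeul, Klartag and Lehec
\cite[Theorem~1.1]{BKL}, whose proof rests on a criterion of Song and Zhang.
It states that there is an absolute constant $C_P$ such that
\begin{equation}\label{eq:KLS}
 \Var_\nu(f)\leq C_P\int|\nabla f|^2\,d\nu
\end{equation}
for every isotropic log-concave probability measure $\nu$ and every locally
Lipschitz $f\in L^2(\nu)$.

We begin with the mean gauge of an isotropic body. Giannopoulos and
E.~Milman \cite{GM} estimated it through centroid bodies. Brazitikos and
Pandis \cite{BP} gave a deterministic proof of $M(K)\leq C\log n/\sqrt n$.
The optimal order $M(K)\leq C\sqrt{\log n/n}$ follows from the work of Bizeul
and Klartag \cite{BK} and the third-moment bound of Letwin \cite{Letwin}; see
also Chen and Klartag \cite{CK}. We determine the leading constant:
\begin{equation}\label{eq:intro-M}
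 M(K)\leq\frac{1+o(1)}{\rho}\sqrt{\frac{2\log n}{n}},
 \qquad
 \rho=\begin{cases}\sqrt3&\text{if }K=-K,\\ 1&\text{in general.}\end{cases}
\end{equation}
Here $o(1)$ tends to zero as $n\to\infty$ and does not depend on $K$. The
cube and the regular simplex show that both values of $\rho$ are optimal.

For the mean width, E.~Milman \cite{Milman} obtained
$M^*(K)\leq C\sqrt n\log^2n$, and the method of \cite{BP} gives
$C\sqrt n\log n$. The optimal order $C\sqrt{n\log n}$ is due to Bizeul
\cite{Bizeul}. Paouris and Pathak \cite{PP} proved the analogous bounds in
the maximal Gaussian measure position, and Brazitikos \cite{Braz} treated the
two positions together. Our second estimate is
\begin{equation}\label{eq:intro-Mstar}
 M^*(K)\leq\frac{1+o(1)}{\rho^*}\sqrt{2n\log n},
 \qquad
 \rho^*=\begin{cases}\sqrt2&\text{if }K=-K,\\ 1&\text{in general.}\end{cases}
\end{equation}
It is asymptotically attained by the cross-polytope and by the regular
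simplex, respectively. The product of \eqref{eq:intro-M} and
\eqref{eq:intro-Mstar} is sharp as well: over isotropic bodies in $\R^n$,
\begin{equation}\label{eq:intro-product}
 \sup_{K=-K}M(K)M^*(K)\sim\sqrt{\tfrac23}\,\log n,
 \qquad
 \sup_KM(K)M^*(K)\sim2\log n.
\end{equation}

Both estimates come from tail bounds that hold in every dimension. For
$r<\rho$, Theorem~\ref{thm:M} gives
\[
 \Pp(G\notin sK)\leq C_r\,n\,e^{-r^2s^2/2},\qquad s>0.
\]
This is what the union bound would give if $K$ had $O(n)$ facets at distance
$r$ from the origin. Theorem~\ref{thm:Mstar} is the corresponding statement
for the polar body.

As in \cite{EL,BK}, we follow a covariance matrix along Eldan's stochastic
localization \cite{Eldan}. The known arguments control it up to a time
$c/\log n$, and the problem is to find the best $c$. Let $F$ be the
logarithmic Laplace transform of the initial measure, or its Legendre
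transform. We show that if $\nabla^2F$ is bounded on $rB_2^n$, then the
covariance, or respectively its inverse, stays bounded up to time
$r^2/(2\log n)$. The admissible values of $r$ are determined by
one-dimensional marginals of the initial measure. This is why symmetry
improves the constants even though localization destroys it.

The passage from the deterministic ball to the random process is
Proposition~\ref{prop:chaos}. It bounds a matrix polynomial, evaluated at
$G/\sqrt{2\log n}$ in the sense of Wick, by its supremum over the unit ball,
provided that all flattenings of its coefficients are bounded.
Section~\ref{sec:chaos} proves this without any use of log-concavity. In
Section~\ref{sec:Laplace} we verify the hypothesis by means of
\eqref{eq:KLS}. The last two sections contain the two estimates.

\section{Flattenings and Gaussian matrix polynomials}\label{sec:chaos}

All tensors are real, and their indices run over orthonormal bases of
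finite-dimensional Euclidean spaces. We write $|T|$ for the Hilbert--Schmidt
norm, $\norm A$ for the operator norm of a matrix, and $T[y]$ for the
contraction of the last indices of $T$ with $y$. Limits are taken as
$n\to\infty$, uniformly over all objects that satisfy the stated hypotheses.
We put
\[
 \tau=\log n,\qquad \eps=(2\log n)^{-1/2}.
\]

A \emph{flattening} of $T$ is a matrix obtained by dividing its indices into
two non-empty groups, the inputs and the outputs. Let $\fl T$ be the largest
operator norm of a flattening. We use three elementary facts.
\begin{itemize}
\item[(F1)] Symmetrization does not increase $\fl T$. Applying a matrix $A$
to one index multiplies it by at most $\norm A$. If at least two indices
remain, $\fl{T[h]}\leq|h|\fl T$.
\item[(F2)] If one or more indices of $S$ are contracted with indices of $T$,
and both tensors keep a free index, the result $R$ satisfies
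$\fl R\leq\fl S\fl T$.
\item[(F3)] If some index of $T$ takes $n$ values, then $|T|^2\leq n\fl T^2$.
Hence, for $p\geq2$, every flattening has Schatten $p$-norm at most
$n^{1/p}\fl T$.
\end{itemize}
To see (F2), fix a flattening of $R$. One of the two tensors, say $S$, has a
free input while the other has a free output. Regard the contracted indices
as outputs of $S$ and inputs of $T$. The flattening of $R$ is then a product
of flattenings of $T$ and $S$, each tensored with an identity.

The first lemma is a martingale form of the iterated non-commutative
Khintchine inequality of Haagerup and Pisier \cite{HP}.

\begin{lemma}\label{lem:Ito}
Let $W$ be a standard Brownian motion. Let $Y_s$ be a progressively
measurable tensor with $d+l$ indices, $d\geq2$, the first of which takes $n$
values, and assume that $\fl{Y_s}\leq b$. Then the iterated It\^o integral
\[
 I=\int_{0<s_1<\dots<s_l<t}Y_{s_1}[dW_{s_1}]\cdots[dW_{s_l}]
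\]
satisfies $(\E\fl I^p)^{1/p}\leq(2^dn)^{1/p}\,b\,(pt)^{l/2}/\sqrt{l!}$ for
every even $p\geq2$.
\end{lemma}

\begin{proof}
For a random tensor $S$, let $N_p(S)$ be the largest value of
$(\E\Tr(A^TA)^{p/2})^{1/p}$ over its flattenings $A$. If
$dZ=\sum_kB_k\,dW_k$ with symmetric matrices $B_k$, It\^o's formula and
H\"older's inequality give
\[
 \frac d{dt}\E\Tr Z^p
 \leq\binom p2\E\Tr\Bigl(Z^{p-2}\sum_kB_k^2\Bigr)
 \leq\binom p2(\E\Tr Z^p)^{1-\frac2p}
 \Bigl(\E\Tr\Bigl(\sum_kB_k^2\Bigr)^{\frac p2}\Bigr)^{\frac2p}.
\]
Apply this to $Z=\left(\begin{smallmatrix}0&A\\A^T&0\end{smallmatrix}\right)$,
where $A$ is a flattening of $\int_0^tY_s[dW_s]$. The two diagonal blocks of
$\sum_kB_k^2$ are Gram matrices of flattenings of $Y_t$. Therefore
\[
 N_p\Bigl(\int_0^tY_s[dW_s]\Bigr)^2\leq p\int_0^tN_p(Y_s)^2\,ds.
\]
Iterate $l$ times, use (F3), and sum over the at most $2^d$ flattenings of $I$.
\end{proof}

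Define the Hermite tensors $\He_l(x)$ by
$e^{\ip hx-|h|^2/2}=\sum_l\ip{h^{\otimes l}}{\He_l(x)}/l!$, with $\He_l(x)$
symmetric. If $Y_s=T$ is constant and symmetric in its last $l$ indices, then
$I=t^{l/2}T[\He_l(W_t/\sqrt t)]/l!$. Consequently,
\begin{equation}\label{eq:rough}
 \bigl(\E\fl{\eps^lT[\He_l(G)]}^p\bigr)^{1/p}\leq C_{d,l}\fl T,
 \qquad p=2\lceil\log n\rceil.
\end{equation}
The aim of this section is a sharp form of \eqref{eq:rough} for matrices.

\begin{proposition}\label{prop:chaos}
Fix $d_0\in\mathbb N$ and $L,\eta>0$. Let $m\leq Ln$. For $0\leq d\leq d_0$,
let $T_d\in\R^n\otimes\R^n\otimes(\R^m)^{\otimes d}$ be symmetric in its first
two indices, with $\fl{T_d}\leq L$. Set
\[
 P(h)=\sum_{d=0}^{d_0}T_d[h^{\otimes d}],\qquad
 A(x)=\sum_{d=0}^{d_0}\eps^dT_d[\He_d(x)],\qquad
 \lambda=\sup_{|h|\leq1}\norm{P(h)}.
\]
If $G$ is a standard Gaussian vector in $\R^m$, then
$\Pp(\norm{A(G)}>\lambda+3\eta)\to0$.
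\end{proposition}

We need two lemmas on tensors $T\in E\otimes V\otimes V'$ with three indices.
Let $\inj T$ be the maximum of $\ip T{z\otimes u\otimes v}$ over unit vectors.
Let $s_N(T)$ be the norm of the operator
\[
 \Sym^NE\otimes V\longrightarrow\Sym^{N-1}E\otimes V'
\]
that applies the flattening $E\otimes V\to V'$ to $V$ and to one factor $E$.
Clearly $s_N(T)\leq\fl T$.

\begin{lemma}\label{lem:symmetric}
If $\fl T\leq1$ and $\inj T\leq\delta$, then, with an absolute constant $C$,
\[
 s_N(T)^{16}\leq C\Bigl(\delta^2+\frac1N+\frac{\log\dim V'}{N^2}\Bigr).
\]
\end{lemma}

This is a statement of quantum de Finetti type; compare Brand\~ao and Harrow
\cite{BH}. The denominator $N^2$ is what matters, since we shall have
$N=O(\log n)$. Step~1 below is the Fock space approach to matrix
concentration, for which see Bandeira, Kunisky, Nizi\'c-Nikolac, Pesenti and
Wang \cite{BKNPW}. The use of Cauchy--Schwarz in Step~3 is modelled on Barnum
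and Knill \cite{BarnumKnill}.

\begin{proof}
It suffices to estimate $s_{N+1}(T)$ for $N\geq2$. Given an orthonormal basis
$(e_k)$ of $E$, view $T$ as a family of matrices $T_k:V\to V'$. The assumption
$\fl T\leq1$ says that $\sum T_k^TT_k\preceq\Id$, that
$\sum T_kT_k^T\preceq\Id$, and that
\[
 \iota:E\to V'\otimes V,\qquad \iota e_k=T_k,
\]
is a contraction.

\emph{Step 1: a commutation identity.} Identify $\Sym^jE$ isometrically with
the $j$-th Wiener chaos over $E$. On this space the derivative $\partial_k$ is
$\sqrt j$ times the contraction of one factor with $e_k$. Multiplication by
the $k$-th coordinate is $\partial_k+\partial_k^*$, and
$\partial_k\partial_l^*=\delta_{kl}+\partial_l^*\partial_k$. Thus
$\mathcal D=\sum_kT_k\otimes\partial_k$ satisfies, on $V'\otimes\Sym^jE$,
\begin{equation}\label{eq:CCR}
 \mathcal D\mathcal D^*=\sum_kT_kT_k^T+\sum_{i=1}^j\Sigma_i,
 \qquad
 \Sigma_i=\sum_{k,l}T_kT_l^T\otimes(e_le_k^T)^{(i)},
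\end{equation}
where the superscript indicates the factor $E$ on which an operator acts. We
have $\Sigma_i=(\iota^{(i)})^*\Theta\,\iota^{(i)}$, where $\Theta$ exchanges
the original copy of $V'$ with the one produced by $\iota$. In particular
$\norm{\Sigma_i}\leq1$.

Let $X=\sum g_kX_k$ be any Gaussian matrix with $D$ columns such that
$|\sum z_kX_k|\leq|z|$ and both $\sum X_kX_k^T$ and $\sum X_k^TX_k$ have norm
at most $N$. By \eqref{eq:CCR} for the families $(X_k)$ and $(X_k^T)$,
multiplication by $X$ or by $X^T$ has $L^2$-norm at most $2\sqrt{N+p}$ on
vector-valued polynomials of degree less than $p$. Applying $p$ alternating
factors to the constant basis vectors gives
$\E\Tr(X^TX)^p\leq D\,(4(N+p))^p$. Hence
\begin{equation}\label{eq:NCK}
 \E\norm X\leq C\sqrt{N+\log D}.
\end{equation}

\emph{Step 2: a correlation between two factors.} Let $b$ be the largest
eigenvalue of $N^{-1}\sum_{i\leq N}\Sigma_i$ on $V'\otimes\Sym^NE$, and let
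$\phi$ be a unit eigenvector. By \eqref{eq:CCR},
\begin{equation}\label{eq:s-b}
 (N+1)\,s_{N+1}(T)^2\leq1+Nb,
\end{equation}
so we may assume that $b>0$. Put
$\mathcal B=N^{-1}(\Id+\sum_{i=2}^N\Sigma_i)$. Again by \eqref{eq:CCR},
$0\preceq\mathcal B\preceq\Id$ on tensors that are symmetric in the factors
$2,\dots,N$. The vector $\psi=\iota^{(1)}\phi$ satisfies
\[
 |\psi|\leq1,\qquad \ip{\Theta\psi}{\psi}=b,\qquad
 |\mathcal B\psi-b\psi|\leq\frac2N.
\]
The Cauchy--Schwarz inequality for $\mathcal B$ therefore yields
\[
 b^2-\frac2N\leq\ip{\Theta\psi}{\mathcal B\psi}
 \leq\ip{\Theta\psi}{\mathcal B\Theta\psi}^{1/2}
 \leq\Bigl(\frac1N+|q|\Bigr)^{1/2},
 \qquad q:=\ip{\Theta\psi}{\Sigma_2\Theta\psi}.
\]
It follows that
\begin{equation}\label{eq:b-q}
 b^4\leq|q|+\frac5N.
\end{equation}

\emph{Step 3: a sum of squares.} Let $(v_a)$ be an orthonormal basis of $V'$,
and define operators $O_{ac}$ on $E$ by $(O_{ac})_{lk}=(T_kT_l^T)_{ac}$. Then
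\[
 \Sigma_i=\sum_{a,c}v_av_c^T\otimes O_{ac}^{(i)},\qquad
 \iota^*(v_cv_a^T\otimes\Id)\iota=O_{ac},\qquad
 q=\sum_{a,c}\bigl\langle\phi,O_{ca}^{(1)}O_{ac}^{(2)}\phi\bigr\rangle.
\]
None of these operators depends on the basis $(e_k)$. Choose it so that
$\phi=\sum_k\sqrt{p_k}\,e_k\otimes\phi_k$ is a singular value decomposition
with respect to one factor $E$. Here $\sum p_k=1$, the vectors
$\phi_k\in V'\otimes\Sym^{N-1}E$ with $p_k>0$ are orthonormal, and we set the
others equal to zero. With $O_{ac}$ acting on one factor $E$ of $\phi_k$,
\[
 q=\sum_{k,l,a,c}\sqrt{p_kp_l}\,(T_kT_l^T)_{ca}\ip{\phi_l}{O_{ac}\phi_k}.
\]
Moreover,
\[
 \sum_{k,l}\sqrt{p_kp_l}\,|T_kT_l^T|^2
 \leq\sum_kp_k\sum_l|T_kT_l^T|^2\leq\sum_kp_k|T_k|^2\leq1.
\]
By Cauchy--Schwarz,
\begin{equation}\label{eq:q-Z}
 q^2\leq Z:=\sum_{k,l,a,c}\sqrt{p_kp_l}\,\ip{\phi_l}{O_{ac}\phi_k}^2.
\end{equation}

\emph{Step 4: squaring the degree.} Define $Ue_k=\phi_k$ and
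$\Psi=(\iota\otimes U^{\otimes(N-1)})\phi$, the maps acting on the $N$ factors
$E$. Then $|\Psi|\leq1$. We regard $\Psi$ as a Hilbert-space-valued polynomial
in independent standard Gaussian vectors $G_2,\dots,G_N\in E$, which lies in
the chaos of degree $N-1$ in each of them. Its total degree is $j=(N-1)^2$.

The projection $U^*U$, applied to any factor, fixes $\phi$. Hence, for each
$2\leq i\leq N$,
\[
 Z=\sum_{a,c}\bigl\langle\phi,O_{ac}^{(1)}(U^*O_{ac}U)^{(i)}\phi\bigr\rangle
 =\frac1{N-1}\,\E\Bigl|\sum_kT_k^T\partial_{i,k}\Psi\Bigr|^2.
\]
Here $\partial_{i,k}$ differentiates in $G_i$, the matrix $T_k^T$ acts on the
copy of $V'$ produced by $\iota$, and we used
$\sum_{a,c}v_cv_a^T\otimes O_{ac}=\sum_{k,l}T_lT_k^T\otimes e_le_k^T$.

Let $X:V'\to V^{N-1}$ be the block column with blocks $\sum_kG_{i,k}T_k^T$.
The sum inside the last expectation is a chaos component of the $i$-th block
of $X\Psi$. Summing over $i$ gives $jZ\leq\E|X\Psi|^2$. The matrix $X$
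satisfies the hypotheses of \eqref{eq:NCK}, and $\norm X$ is a
$\delta$-Lipschitz function of $(G_2,\dots,G_N)$. By hypercontractivity,
$\norm\Psi_{L^{2+2/j}}\leq(1+2/j)^{j/2}\leq e$. H\"older's inequality and
Gaussian concentration now give
\[
 jZ\leq e^2\bigl(\E\norm X^{2j+2}\bigr)^{1/(j+1)}
 \leq C\bigl(N+\log\dim V'+\delta^2j\bigr).
\]
Combine this with \eqref{eq:s-b}, \eqref{eq:b-q} and \eqref{eq:q-Z}.
\end{proof}

The second lemma is a weak regularity lemma, in the spirit of Frieze and
Kannan \cite{FK}, which preserves the bounds on the flattenings.

\begin{lemma}\label{lem:regularity}
Let $T\in E\otimes V\otimes V'$ satisfy $\fl T\leq1$, and let $\delta>0$. Then
$T=R+S$, where $\fl R\leq1$, $\fl S\leq1$, $\inj R\leq\delta$, and
\[
 S=\sum_ac_a\,z_a\otimes u_a\otimes v_a
\]
is a finite sum with $c_a>0$ and unit vectors $z_a,u_a,v_a$. Each of the
matrices $\sum c_az_az_a^T$, $\sum c_au_au_a^T$ and $\sum c_av_av_a^T$ has norm
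at most $1/(2\delta)$.
\end{lemma}

\begin{proof}
Let $R$ be the point of the convex set $\{\inj\cdot\leq\delta\}$ nearest to
$T$ in the Hilbert--Schmidt norm. Then $S=T-R$ belongs to the normal cone at
$R$. It is therefore a sum of the stated form, with
$\ip R{z_a\otimes u_a\otimes v_a}=\delta$ for all $a$. Each such triple
maximizes the trilinear form $R$, so $R(\cdot,u_a,v_a)=\delta z_a$. For $z\in E$
we obtain
\[
 |z|^2\geq|T(z,\cdot,\cdot)|^2
 =|R(z,\cdot,\cdot)|^2+|S(z,\cdot,\cdot)|^2+2\delta\sum_ac_a\ip{z_a}z^2.
\]
The same computation applies to the other two indices.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:chaos}]
After rescaling and symmetrizing, we may assume that $\fl{T_d}\leq1$ and that
$T_d$ is symmetric in its last $d$ indices. Since $A$ can be replaced by $-A$,
it is enough to bound its largest eigenvalue. Constants may depend on $d_0$,
$L$ and $\eta$. Let $\Pi(x)$ be the spectral projection of $A(x)$ for the
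interval $(\lambda+\eta,\infty)$.

\emph{Step 1: a fixed direction.} We claim that, for each fixed $\gamma>0$,
\begin{equation}\label{eq:fixed}
 n\sup_{|u|=1}\Pp\bigl(|\Pi(G)u|\geq\gamma\bigr)\to0.
\end{equation}
Choose $\beta\in(0,1)$ and $k\in\mathbb N$, depending only on
$d_0,\eta,\gamma$, such that $\norm{P(h)}\leq\lambda+\eta/2$ for
$|h|\leq1+\beta$, and $\gamma(\lambda+\eta)^k\geq2(\lambda+\eta/2)^k$. Write
$A_h=A(G+h/\eps)$. The addition formula for Hermite tensors reads
\[
 A_h-P(h)=\sum_{1\leq l\leq d\leq d_0}\binom dl\eps^l\,
 T_d[\He_l(G)][h^{\otimes(d-l)}].
\]
By \eqref{eq:rough}, $\E\sup_{|h|\leq2}\norm{A_h}\leq C$. For a fixed unit
vector $u$ and $0\leq i<k$,
\[
 \sup_{|h|\leq2}\bigl|(A_h-P(h))P(h)^iu\bigr|
 \leq C_k\,\eps\sum_{l,d,d_1,\dots,d_i}
 \bigl|T_d[\He_l(G)]\,T_{d_1}\cdots T_{d_i}u\bigr|.
\]
On the right, matrix products are taken in the first two indices and all other
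indices are left free. Each $T_d$ is a contraction from $\R^n$ to
$\R^n\otimes(\R^m)^{\otimes d}$, so each summand has second moment at most
$l!$. Since
\[
 A_h^k-P(h)^k=\sum_{i<k}A_h^{k-1-i}(A_h-P(h))P(h)^i,
\]
Markov's inequality gives a set $\mathcal G\subset\R^m$, of Gaussian measure at
least $1/2$, such that for large $n$
\[
 |A(x+h/\eps)^ku|\leq(\lambda+\eta/2)^k+C_k'\eps<\gamma(\lambda+\eta)^k
 \qquad(x\in\mathcal G,\ |h|\leq1+\beta).
\]
If $|\Pi(y)u|\geq\gamma$, then $|A(y)^ku|\geq\gamma(\lambda+\eta)^k$, so $y$ is
at distance at least $(1+\beta)/\eps$ from $\mathcal G$. By Gaussian
isoperimetry, this has probability at most $n^{-(1+\beta)^2}$. This proves
\eqref{eq:fixed}.

\emph{Step 2: a test function.} Define the matrix-valued functions
\[
 \Phi=\exp\Bigl(\frac\tau\eta\bigl(A-(\lambda+3\eta)\Id\bigr)\Bigr),
 \qquad f=\frac{\Phi}{\sqrt{1+|\Phi|^2}}.
\]
Then $|f|\leq1$, and $|f|^2\geq1/2$ whenever $A$ has an eigenvalue above
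$\lambda+3\eta$. It thus suffices to prove that $\E|f|^2\to0$.

The divided difference of the exponential at $s,t$ is at most $(e^s+e^t)/2$.
Computing in an eigenbasis of $A$, we get
$|\nabla\Phi|^2\leq(\tau/\eta)^2\Tr\bigl(\Phi^2\sum_i(\partial_iA)^2\bigr)$, and
hence $|\nabla f|\leq(\tau/\eta)\fl{\nabla A}$. Since
$\E\fl{\nabla A}^2\leq C\eps^2$ by \eqref{eq:rough},
\begin{equation}\label{eq:energy}
 \E|\nabla f|^2\leq C\tau.
\end{equation}

Let $G'$ be an independent copy of $G$, and put
\[
 y=e^{-1/\tau}x+\sqrt{1-e^{-2/\tau}}\,G',\qquad
 g(x)=\E_{G'}f(y),\qquad J_l=\tau^{-l/2}\nabla^lg.
\]
The chaos components of $f$ and $g$ are related by $g_j=e^{-j/\tau}f_j$. Also,
\[
 \nabla^lg(x)=(e^{2/\tau}-1)^{-l/2}\,\E_{G'}\bigl[\He_l(G')\otimes f(y)\bigr].
\]
Matrices will act on $J_l$ through the row index of $g$. Bessel's inequality
gives
\[
 |J_l(x)|^2\leq l!,\qquad
 |(\Id-\Pi(x))J_l(x)|^2\leq l!\,\E_{G'}|(\Id-\Pi(x))f(y)|^2.
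\]
Let $\Pi'$ be the spectral projection of $A$ for $[\lambda+2\eta,\infty)$. Then
$|(\Id-\Pi')f|^2\leq ne^{-2\tau}=1/n$. The Davis--Kahan inequality \cite{DK}
gives
\[
 \norm{(\Id-\Pi(x))\Pi'(y)}\leq\eta^{-1}\norm{A(x)-A(y)}.
\]
For $x=G$, the difference $A(x)-A(y)$ has the form
$\sum_d\eps^dT_d'[\He_d(G,G')]$, and $\fl{T_d'}\leq C\tau^{-1/2}$ by (F1). By
\eqref{eq:rough}, its norm tends to zero in $L^2$. Therefore
\begin{equation}\label{eq:range}
 \E|(\Id-\Pi)J_l|^2\to0,\qquad 0\leq l\leq d_0.
\end{equation}

\emph{Step 3: reduction to fixed directions.} Fix $1\leq l\leq d\leq d_0$. View
$T_d$ as a tensor with three indices, and as a map $E\otimes V\to V'$, where
\[
 E=(\R^m)^{\otimes l},\qquad V=\R^n,\qquad
 V'=(\R^m)^{\otimes(d-l)}\otimes\R^n.
\]
We claim that
\begin{equation}\label{eq:TJ}
 \E|T_dJ_l|^2\to0.
\end{equation}
Fix $\delta>0$ and write $T_d=R+S$ as in Lemma~\ref{lem:regularity}.

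A symmetric tensor of order $j$ over $\R^m$ is symmetric in
$\lfloor j/l\rfloor$ disjoint blocks of $l$ indices. On the $j$-th chaos,
$\nabla^l$ singles out one block and multiplies by $\sqrt{j!/(j-l)!}$. Since
different chaoses are orthogonal and $\E|f|^2\leq1$,
\[
 \E|RJ_l|^2\leq\sup_{j\geq l}\,(j/\tau)^le^{-2j/\tau}
 s_{\lfloor j/l\rfloor}(R)^2\leq C\delta^{1/8}+o(1).
\]
For the last inequality, use $s_N(R)\leq1$ when $j\leq\tau^{3/4}$. For larger
$j$, use Lemma~\ref{lem:symmetric} and $\log\dim V'\leq C\tau$.

By \eqref{eq:range}, we may replace $SJ_l$ by $S\Pi J_l$. Denote by $J_l(z)$ the
contraction of $J_l$ with $z\in E$. The bound on $\sum c_av_av_a^T$ gives
\[
 |S\Pi J_l|^2\leq\frac1{2\delta}\sum_ac_a|\Pi u_a|^2|J_l(z_a)|^2.
\]
The other two bounds give $\sum c_a|J_l(z_a)|^2\leq l!/(2\delta)$ and
$\sum c_a\leq n/(2\delta)$. Separating the terms with $|\Pi u_a|<\gamma$, we find
\[
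 \E|S\Pi J_l|^2\leq\frac{l!}{4\delta^2}
 \Bigl(\gamma^2+n\sup_{|u|=1}\Pp(|\Pi u|\geq\gamma)\Bigr).
\]
Let $n\to\infty$ and use \eqref{eq:fixed}; then let $\gamma\to0$, and finally
$\delta\to0$. This proves \eqref{eq:TJ}.

\emph{Step 4: conclusion.} For $d\geq1$, Gaussian integration by parts gives
\[
 \eps^d\,\E\ip g{T_d[\He_d(G)]g}
 =2^{-d/2}\sum_{l=0}^d\binom dl\E\ip{J_{d-l}}{T_dJ_l}.
\]
The terms $l=0$ and $l=d$ are equal, so \eqref{eq:TJ} implies
$\E\ip g{(A-T_0)g}\to0$. On the other hand,
$\norm{T_0}=\norm{P(0)}\leq\lambda$, whence
$\ip{\Pi g}{(A-T_0)\Pi g}\geq\eta|\Pi g|^2$. Using \eqref{eq:range} with $l=0$,
together with $|g|\leq1$ and $\E\norm A^2\leq C$, we conclude that
$\E|g|^2\to0$. Finally, for any $B>0$, split the chaos expansion of $f$ at
degree $B\tau$. By \eqref{eq:energy},
\[
 \E|f|^2\leq e^{2B}\,\E|g|^2+\frac CB.
\]
Hence $\E|f|^2\to0$.
\end{proof}

\section{Laplace transforms and tilted cumulants}\label{sec:Laplace}

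Let $\nu$ be a log-concave probability measure with a density on $\R^n$, and let
\[
 \Lambda(\xi)=\log\int e^{\ip\xi x}\,d\nu(x),\qquad
 \Lambda^*(x)=\sup_\xi\bigl\{\ip\xi x-\Lambda(\xi)\bigr\}.
\]
The derivatives of $\Lambda$ at $\xi$ are the cumulants of the log-concave
measure $e^{\ip\xi x-\Lambda(\xi)}d\nu(x)$. We use $\Lambda^*$ only when the
support of $\nu$ is a convex body. In that case $\nabla\Lambda$ is a
diffeomorphism from $\R^n$ onto the interior of the support, with inverse
$\nabla\Lambda^*$.

We recall two one-dimensional facts. If $Z\geq0$ is a log-concave random
variable, then
\begin{equation}\label{eq:moments}
 p\longmapsto\bigl(\E Z^p/\Gamma(p+1)\bigr)^{1/p}
 \quad\text{is non-increasing on }(0,\infty);
\end{equation}
see \cite[Chapter~2]{BGVV}. Every centered log-concave random variable $Y$
satisfies $|\E Y^3|\leq2(\E Y^2)^{3/2}$; see Bubeck and Eldan \cite{BE}. As
they observed, it follows that the restriction of $F=\Lambda$ or $F=\Lambda^*$
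to any line satisfies
\begin{equation}\label{eq:sc}
 \Bigl|\bigl((F'')^{-1/2}\bigr)'\Bigr|\leq1.
\end{equation}
Integrating \eqref{eq:sc}, with $a^2=\ip{\nabla^2F(x)y}y$ and $a\geq0$, gives
\[
 F(x+y)+F(x-y)-2F(x)\geq2\bigl(a-\log(1+a)\bigr).
\]
Consequently, for $r<r'$,
\begin{equation}\label{eq:Hessian}
 0\leq F\leq b\ \text{ on }r'B_2^n
 \quad\Longrightarrow\quad
 \norm{\nabla^2F}\leq L(b,r'-r)\ \text{ on }rB_2^n,
\end{equation}
with a bound that does not depend on $n$.

For $F=\Lambda$ and flattenings with a single input, the next estimate is the
cumulant bound of \cite{BKL}.

\begin{lemma}\label{lem:cumulants}
Let $F=\Lambda$ or $F=\Lambda^*$, let $x$ be an interior point of its domain,
and put $H=\nabla^2F(x)$. With an absolute constant $C$,
\[
 \fl{(H^{-1/2})^{\otimes d}\,\nabla^dF(x)}\leq C^dd!,\qquad d\geq2.
\]
In particular, $\fl{\nabla^dF(x)}\leq C^dd!\norm H^{d/2}$.
\end{lemma}

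\begin{proof}
After a tilt and an affine change of variables, we may assume that $x=0$ and
that $\nu$ is isotropic. Define symmetric tensors $\mathsf P_a(y)$ by
\[
 e^{\ip\xi y-\Lambda(\xi)}=\sum_{a\geq0}\ip{\xi^{\otimes a}}{\mathsf P_a(y)}.
\]
For a symmetric tensor $S$ of order $a\geq1$, the polynomial
$\ip S{\mathsf P_a}$ has mean zero and gradient $S[\mathsf P_{a-1}]$. By
\eqref{eq:KLS} and induction, its norm in $L^2(\nu)$ is at most $C_P^{a/2}|S|$.
Therefore
\[
 e^{\Lambda(\xi+\xi')-\Lambda(\xi)-\Lambda(\xi')}
 =1+\sum_{a,b\geq1}\ip{\xi^{\otimes a}}{\Gamma_{ab}\,\xi'^{\otimes b}},
 \qquad
 \Gamma_{ab}=\int\mathsf P_a\mathsf P_b^T\,d\nu,
\]
and $\norm{\Gamma_{ab}}\leq C_P^{(a+b)/2}$. On formal series of this kind, the
norm $\sum c^{a+b}\norm{\Gamma_{ab}}$ is submultiplicative, because the
coefficients of a product are sums of compressions of tensor products. For a
small absolute $c>0$, the sum over $a,b\geq1$ has norm at most $1/2$. The
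logarithm of the whole series then has norm at most $1$. Its coefficient of
bidegree $(a,b)$ is the flattening of $\nabla^{a+b}\Lambda(0)/(a!\,b!)$ with $a$
outputs. This proves the assertion for $\Lambda$.

For $\Lambda^*$, write the Taylor series as
\[
 \nabla\Lambda(\xi)=\xi+\sum_{i\geq2}U_i[\xi^{\otimes i}],\qquad
 \nabla\Lambda^*(y)=\sum_{j\geq1}S_j[y^{\otimes j}],
\]
where $\fl{U_i}\leq C^i$, $S_j=\nabla^{j+1}\Lambda^*(0)/j!$ and $S_1=\Id$. The
two maps are inverse to each other. Hence, for $j\geq2$, the tensor $-S_j$ is
the symmetrization of
\[
 \sum_{i\geq2}\ \sum_{j_1+\dots+j_i=j}U_i[S_{j_1},\dots,S_{j_i}],
\]
where the first index of each $S$ is contracted with an index of $U_i$. By (F2)
and induction, $\fl{S_j}$ is at most the $j$-th Taylor coefficient of the
solution of $w=t+\sum_{i\geq2}C^iw^i$, $w(0)=0$. This solution is analytic near
$t=0$, so $\fl{S_j}\leq C_1^j$.
\end{proof}

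We now consider tensors that evolve, up to a bounded drift, like the
derivatives of $F$ at a Brownian point.

\begin{proposition}\label{prop:process}
Fix positive constants $r,L,B$ and $(C_d)_{d\geq2}$. Let $F$ be smooth near
$rB_2^n$, with $\norm{\nabla^2F}\leq L$ and $\fl{\nabla^dF}\leq B^dd!$ on
$rB_2^n$ for all $d\geq2$. Let $W$ be a standard Brownian motion in $\R^n$. Let
$\kappa_d(t)$, $d\geq2$, be continuous adapted symmetric tensors with
$\kappa_d(0)=\nabla^dF(0)$. Suppose that, up to the time
$\zeta=\inf\{t:\norm{\kappa_2(t)}\geq L+2\}$, they are defined and satisfy
\begin{equation}\label{eq:hierarchy}
 d\kappa_d=\kappa_{d+1}[dW]+R_d\,dt,\qquad
 \fl{\kappa_d}\leq B^dd!,\qquad \fl{R_d}\leq C_d.
\end{equation}
Then $\Pp(\zeta\leq t_*)\to0$, where $t_*=r^2/(2\log n)$.
\end{proposition}

\begin{proof}
Fix a large integer $k$, depending only on $r$ and $B$, and put
$\alpha=r/\sqrt k$. We require in particular that $16B\alpha\leq1$. Let
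$t_i=it_*/k$ and write $W_{t_i}-W_{t_{i-1}}=\alpha\eps G_i$. The vectors
$G_1,\dots,G_k$ are independent standard Gaussians.

Fix $d\geq2$ and $l\geq1$. Iterating \eqref{eq:hierarchy}, we obtain on
$\{\zeta>t_i\}$
\begin{equation}\label{eq:Taylor-random}
 \kappa_d(t_i)=\sum_{j<l}\frac{(\alpha\eps)^j}{j!}\,
 \kappa_{d+j}(t_{i-1})[\He_j(G_i)]+I+I'.
\end{equation}
Here $I$ is the $l$-fold iterated integral of
$\mathbf 1_{\{s<\zeta\}}\kappa_{d+l}(s)$ over $[t_{i-1},t_i]$. The term $I'$ is
the sum, over $0\leq j<l$, of the $j$-fold iterated integrals of
$\int_{t_{i-1}}^s\mathbf 1_{\{u<\zeta\}}R_{d+j}(u)\,du$. Apply
Lemma~\ref{lem:Ito} with $p=2\lceil\tau/l\rceil$. It shows that $\fl{I'}\to0$ in
probability. For large $n$ it also gives
\[
 (\E\fl I^p)^{1/p}
 \leq e^lB^{d+l}(d+l)!\,\frac{(2\alpha^2/l)^{l/2}}{\sqrt{l!}}
 \leq(2B)^dd!\,(8B\alpha)^l\leq(2B)^dd!\,2^{-l},
\]
where we used $(d+l)!\leq2^{d+l}d!\,l!$. Since $p\to\infty$, with probability
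tending to one we have $\fl{I+I'}\leq(2B)^dd!\,2^{1-l}$.

There is a parallel deterministic expansion. Let
$h=(h_1,\dots,h_k)\in\R^{kn}$ with $|h|\leq1$. The points
$x_i=\alpha(h_1+\dots+h_i)$ lie in $rB_2^n$, and Taylor's formula gives
\begin{equation}\label{eq:Taylor}
 \Bigl\|\nabla^dF(x_i)-\sum_{j<l}\frac{\alpha^j}{j!}\,
 \nabla^{d+j}F(x_{i-1})[h_i^{\otimes j}]\Bigr\|_{\mathrm f}
 \leq(2B)^dd!\,2^{-l}.
\end{equation}

For a multi-index $\mathbf j=(j_1,\dots,j_i)$, put
$T_{d,\mathbf j}=\alpha^{|\mathbf j|}\nabla^{d+|\mathbf j|}F(0)/\mathbf j!$. We
claim that for all $0\leq i\leq k$, $d\geq2$ and $\eta>0$ there is a finite set
$\mathcal J$ of multi-indices, depending only on $i,d,\eta,r,B$, with the
following two properties. First,
\[
 \Bigl\|\nabla^dF(x_i)-\sum_{\mathbf j\in\mathcal J}T_{d,\mathbf j}
 [h_1^{\otimes j_1}\otimes\dots\otimes h_i^{\otimes j_i}]\Bigr\|_{\mathrm f}
 \leq\eta\qquad(|h|\leq1).
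\]
Second, on $\{\zeta>t_i\}$ and outside an event of probability $o(1)$,
\[
 \Bigl\|\kappa_d(t_i)-\sum_{\mathbf j\in\mathcal J}\eps^{|\mathbf j|}
 T_{d,\mathbf j}[\He_{j_1}(G_1)\otimes\dots\otimes\He_{j_i}(G_i)]
 \Bigr\|_{\mathrm f}\leq\eta.
\]
For $i=0$ both errors vanish. For the inductive step, choose $l$ so that the
remainders in \eqref{eq:Taylor-random} and \eqref{eq:Taylor} are at most
$\eta/2$. Then insert the approximations at step $i-1$, for the orders
$d,\dots,d+l-1$, with accuracy $\eta'$. In \eqref{eq:Taylor} this causes an
error at most $e^\alpha\eta'$, by (F1). In \eqref{eq:Taylor-random} the error
tensors are independent of $G_i$. Thus \eqref{eq:rough}, applied conditionally,
bounds their contribution by $C_{d,l,\alpha}\eta'$ with probability $1-o(1)$. A
small enough $\eta'$ proves the claim.

Take $d=2$ and $\eta=1/5$. The tensor
$\He_{j_1}(G_1)\otimes\dots\otimes\He_{j_i}(G_i)$ is a coordinate block of
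$\He_{|\mathbf j|}(G_1,\dots,G_k)$. The two sums above are therefore of the form
$P(h)$ and $A(G)$ in Proposition~\ref{prop:chaos}, with $m=kn$ and
$\lambda\leq L+\eta$. Their degree and the bounds on their coefficients do not
depend on $n$. We conclude that
\[
 \Pp\bigl(\zeta>t_i,\ \norm{\kappa_2(t_i)}>L+1\bigr)\to0.
\]

It remains to control $\kappa_2$ between consecutive times. By
Lemma~\ref{lem:Ito} and Doob's inequality, with $p=2\lceil\tau\rceil$, the random
variable
\[
 \sup_{t_i\leq t\leq t_{i+1}}
 \Bigl\|\int_{t_i}^t\mathbf 1_{\{s<\zeta\}}\kappa_3(s)[dW_s]\Bigr\|
\]
has $L^p$-norm at most $CB^3\alpha$. This is at most $1/4$ if $k$ was chosen
large enough, and then the variable exceeds $1/2$ with probability $o(1)$. The
drift contributes $O(1/\log n)$. Hence $\Pp(t_i<\zeta\leq t_{i+1})\to0$ for each
$0\leq i<k$.
\end{proof}

\section{The mean-gauge estimate}

\begin{theorem}\label{thm:M}
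Let $K\subset\R^n$ be an isotropic convex body. Put $\rho=\sqrt3$ if $K=-K$,
and $\rho=1$ otherwise. For every $0<r<\rho$ there is a constant $C_r$,
independent of $n$ and $K$, such that
\[
 \Pp(\norm G_K>s)\leq C_r\,n\,e^{-r^2s^2/2},\qquad s>0.
\]
Consequently,
\[
 M(K)\leq\frac{1+o(1)}\rho\sqrt{\frac{2\log n}n}.
\]
\end{theorem}

\begin{proof}
Let $Y$ be a centered log-concave random variable of variance one, and suppose
that $Y\leq b$ almost surely. Applying \eqref{eq:moments} to $b-Y$ gives
$1+b^2\leq2b^2$, so $b\geq1$. If $Y$ is symmetric, its law is a mixture of
uniform laws on symmetric subintervals of $[-b,b]$, so $b\geq\sqrt3$.

Fix $r<r'<\rho$. We have shown that $\Pp(Y>r')>0$ for every law in the relevant
class. This class is weakly compact and the probability is lower
semicontinuous, so $\Pp(Y>r')\geq\beta$ for some $\beta=\beta(r')>0$. If $\Lambda$
is the logarithmic Laplace transform of $\mu_K$, it follows that
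\[
 \Lambda(\xi)\geq r'|\xi|+\log\beta,\qquad\text{and hence}\qquad
 0\leq\Lambda^*\leq\log(1/\beta)\ \text{ on }r'B_2^n.
\]
By \eqref{eq:Hessian} and Lemma~\ref{lem:cumulants}, $F=\Lambda^*$ satisfies the
hypotheses of Proposition~\ref{prop:process}, with constants independent of $n$
and $K$.

We use the version of stochastic localization in which the barycenter is itself
a Brownian motion, as in Eldan, Mikulincer and Zhai \cite{EMZ}. It can be
constructed directly. For a symmetric matrix $Q$, let
\[
 \Lambda_Q(\xi)=\log\int e^{\ip\xi y-\ip{Qy}y/2}\,d\mu_K(y).
\]
By the implicit function theorem, $\Lambda_Q^*(x)$ is jointly smooth in $Q$ and
$x\in\operatorname{int}K$. Given a Brownian motion $W$, solve pathwise the
ordinary differential equation
\[
 \dot Q_t=H_t^2,\qquad H_t=\nabla^2\Lambda_{Q_t}^*(W_t),\qquad Q_0=0,
\]
and set $\kappa_d(t)=\nabla^d\Lambda_{Q_t}^*(W_t)$.

Since $Q_t\succeq0$, the point $W_t$ is the barycenter of a log-concave measure
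on $K$ with covariance $H_t^{-1}$. By the first paragraph of the proof,
\[
 W_t+\norm{H_t}^{-1/2}B_2^n\subseteq K.
\]
As long as $\norm{H_t}\leq L+2$, the point $W_t$ therefore stays in a compact
subset of $\operatorname{int}K$, and $Q_t$ grows at most linearly. Thus the
solution exists up to the time $\zeta$, and $W_t\in K$ for $t\leq\zeta$.
Lemma~\ref{lem:cumulants} gives the required bound on $\fl{\kappa_d}$.

We compute the drift. Write $H(x)=\nabla^2\Lambda_{Q_t}^*(x)$. The tilted measure
with barycenter $x$ has covariance $H(x)^{-1}$, so differentiation of the
Legendre transform yields
\[
 \partial_t\Lambda_{Q_t}^*(x)
 =\tfrac12|H_tx|^2+\tfrac12\Tr\bigl(H_t^2H(x)^{-1}\bigr).
\]
It\^o's formula adds $\frac12\Delta\Lambda_{Q_t}^*=\frac12\Tr H(x)$. Subtracting
$\Tr H_t$, which does not depend on $x$, we obtain
$d\kappa_d=\kappa_{d+1}[dW]+R_d\,dt$ with
\[
 R_d=\frac12\nabla_x^d\Bigl(|H_tx|^2
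 +\Tr\bigl[(H(x)-H_t)H(x)^{-1}(H(x)-H_t)\bigr]\Bigr)\Big|_{x=W_t}.
\]
Both factors $H(x)-H_t$ vanish at $x=W_t$. By the Leibniz rule, the derivative
of the trace is therefore a sum of cyclic contractions of at least two tensors
$\kappa_j$, each of which keeps a free index. The number of terms depends only on
$d$. Every link of the cycle but one carries a matrix $H_t^{-1}$. Write
$\kappa_j=(H_t^{1/2})^{\otimes j}\widetilde\kappa_j$. All the matrices $H_t^{-1}$
then cancel, and $\fl{\widetilde\kappa_j}\leq C^jj!$ by
Lemma~\ref{lem:cumulants}. Contract the tensors one at a time, the last one along
two indices. By (F1) and (F2), $\fl{R_d}\leq C(d,L)$ up to the time $\zeta$.

Proposition~\ref{prop:process} now gives $\Pp(W_{t_*}\in K)\to1$. In particular,
there is an integer $n_0=n_0(r)$ such that
\begin{equation}\label{eq:median}
 \Pp\Bigl(\norm G_K\leq\frac{\sqrt{2\log n}}r\Bigr)\geq\frac12
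 \qquad\text{whenever }n\geq n_0.
\end{equation}

Let $n$ and $s$ now be arbitrary, and put $N=\lfloor e^{r^2s^2/2}/n\rfloor$. If
$N<n_0$, the asserted tail bound is trivial for $C_r\geq n_0$. Otherwise we apply
\eqref{eq:median} to the Cartesian power $K^N\subset\R^{nN}$, which is isotropic,
and is symmetric if $K$ is. This gives $\Pp(\norm G_K\leq s)^N\geq1/2$, and hence
\[
 \Pp(\norm G_K>s)\leq\frac{\log2}N\leq2n\,e^{-r^2s^2/2}.
\]
Finally, integration of the tail gives
\[
 \E\norm G_K\leq s_0+\frac1{r^2s_0},\qquad s_0=\frac{\sqrt{2\log(C_rn)}}r.
\]
Since $r<\rho$ is arbitrary, \eqref{eq:polar} gives the estimate for $M(K)$.
\end{proof}

\section{The mean-width estimate}

\begin{theorem}\label{thm:Mstar}
Let $K\subset\R^n$ be an isotropic convex body, and let $c_n=\sqrt{(n+1)(n+2)}$.
Put $\rho^*=\sqrt2$ if $K=-K$, and $\rho^*=1$ otherwise. For every $0<r<\rho^*$
there is a constant $C_r$, independent of $n$ and $K$, such that
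\[
 \Pp\bigl(h_K(G)>c_ns\bigr)\leq C_r\,n\,e^{-r^2s^2/2},\qquad s>0.
\]
Consequently,
\[
 M^*(K)\leq\frac{1+o(1)}{\rho^*}\sqrt{2n\log n}.
\]
\end{theorem}

\begin{proof}
Call a convex body $D$, with the origin in its interior, \emph{admissible} if the
probability measure $\nu$ with density proportional to $e^{-h_D}$ is isotropic.
The body $D=c_nK^\circ$ is admissible. Indeed, $h_D=c_n\norm\cdot_K$, so $\nu$ is
the law of $ZX/c_n$, where $X\sim\mu_K$ and $Z$ is an independent Gamma variable
of shape $n+1$, for which $\E Z^2=c_n^2$. For this body,
$\norm G_D=h_K(G)/c_n$.

Cartesian powers of admissible bodies are admissible. By the last paragraph of the
preceding proof, it suffices to establish \eqref{eq:median}, with $D$ in place of
$K$, for all admissible $D$ when $r<1$, and for all symmetric admissible $D$ when
$r<\sqrt2$.

Let $\Lambda$ be the logarithmic Laplace transform of $\nu$. It is non-negative,
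its domain is $\operatorname{int}D$, and it tends to infinity at $\partial D$. By
\eqref{eq:sc}, its second derivative along a unit vector $\theta$, at the point
$t\theta$, is at most $(1-|t|)^{-2}$ for $|t|<1$. Hence $B_2^n\subseteq D$, and
$\Lambda$ is bounded on $r'B_2^n$ by a function of $r'<1$ alone. If $D$ is
symmetric, \eqref{eq:moments} gives $\E Y^{2j}\leq(2j)!/2^j$ for each
one-dimensional marginal $Y$, and so
\[
 \Lambda(\xi)\leq-\log\bigl(1-|\xi|^2/2\bigr),\qquad|\xi|<\sqrt2.
\]
In both cases \eqref{eq:Hessian} and Lemma~\ref{lem:cumulants} show that
$F=\Lambda$ satisfies the hypotheses of Proposition~\ref{prop:process}, with
constants independent of $n$ and $D$.

This time we use the standard stochastic localization; see \cite{Eldan,LV}. It
consists of probability measures
\[
 d\nu_t(x)\propto e^{\ip{\theta_t}x-t|x|^2/2}\,d\nu(x),\qquad
 d\theta_t=a_t\,dt+dW_t,\qquad\theta_0=0,
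\]
where $a_t$ is the barycenter of $\nu_t$. For every polynomial $\varphi$,
\[
 d\int\varphi\,d\nu_t=\Bigl\langle\int\varphi(x)(x-a_t)\,d\nu_t(x),dW_t\Bigr\rangle.
\]
Let $\Lambda_t$ be the logarithmic Laplace transform of $\nu_t$. By It\^o's
formula, as an identity between Taylor series at $\xi=0$,
\[
 d\Lambda_t(\xi)=\ip{\nabla\Lambda_t(\xi)-a_t}{dW_t}
 -\tfrac12|\nabla\Lambda_t(\xi)-a_t|^2\,dt.
\]
Thus the cumulants $\kappa_d(t)=\nabla^d\Lambda_t(0)$ satisfy
$da_t=\kappa_2(t)\,dW_t$ and $d\kappa_d=\kappa_{d+1}[dW]+R_d\,dt$. Here $R_d$ is a
fixed linear combination of contractions of $\kappa_{i+1}$ with $\kappa_{d-i+1}$
along one index, where $1\leq i\leq d-1$. Lemma~\ref{lem:cumulants} and (F2) give
\eqref{eq:hierarchy}. Therefore $\Pp(\zeta>t_*)\to1$.

The gradient of the density of $\nu_t$ has integral zero, and $\nabla h_D\in D$
almost everywhere. It follows that
\[
 W_t-\int_0^ts\,\kappa_2(s)\,dW_s=\theta_t-ta_t=\int\nabla h_D\,d\nu_t\in D.
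\]
On the event $\{\zeta>t_*\}$ we consequently have
\begin{equation}\label{eq:W-V}
 \norm{W_{t_*}}_D\leq1+\norm V_D,\qquad
 V=\int_0^{t_*}\Gamma_s\,dW_s,\qquad
 \Gamma_s=\mathbf 1_{\{s<\zeta\}}\,s\,\kappa_2(s).
\end{equation}
We estimate $V$ by the martingale comparison used in \cite{EL}. We have
$0\preceq\Gamma_s\preceq b\Id$ with $b=(L+2)t_*$. If $W'$ is an independent
Brownian motion, both vectors
\[
 V\pm\int_0^{t_*}(b^2\Id-\Gamma_s^2)^{1/2}\,dW_s'
\]
have the law of $b\sqrt{t_*}\,G$, by L\'evy's characterization. Convexity gives
$\E\norm V_D\leq b\sqrt{t_*}\,\E\norm G_D$.

Let $m_D$ be the median of $\norm G_D$. Since $B_2^n\subseteq D$, the gauge is
$1$-Lipschitz, and $\E\norm G_D\leq m_D+1$. By \eqref{eq:W-V} and Markov's
inequality, with probability at least $3/4-o(1)$,
\[
 \norm{W_{t_*}}_D\leq1+4b\sqrt{t_*}\,(m_D+1).
\]
For large $n$ this implies $m_D\leq t_*^{-1/2}+4b(m_D+1)$. As $b\to0$, we obtain
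\[
 m_D\leq(1+o(1))\frac{\sqrt{2\log n}}r.
\]
Applying this with a slightly larger value of $r$ gives \eqref{eq:median} for $D$.
\end{proof}

\begin{remark}[Optimality of the constants]
The isotropic cube is $\sqrt3B_\infty^n$ and the isotropic cross-polytope is
$(c_n/\sqrt2)B_1^n$. Since $\E\norm G_\infty\sim\sqrt{2\log n}$, they give
asymptotic equality in the symmetric cases of \eqref{eq:intro-M} and
\eqref{eq:intro-Mstar}, respectively. If $v_0,\dots,v_n$ are the unit vectors
pointing to the vertices of the isotropic regular simplex $\Delta_n$, then
\[
 \norm x_{\Delta_n}=\sqrt{\frac n{n+2}}\,\max_i\ip x{-v_i},\qquad
 h_{\Delta_n}(x)=\sqrt{n(n+2)}\,\max_i\ip x{v_i}.
\]
Since $\E\max_i\ip G{v_i}\sim\sqrt{2\log n}$, the simplex gives asymptotic
equality in both general estimates. Finally, let $k=\lfloor n/\log n\rfloor$, and
let $K$ be the product of the isotropic cube in $\R^k$ and the isotropic
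cross-polytope in $\R^{n-k}$. Its gauge dominates that of the first factor, and its
support function dominates that of the second. As $\log k\sim\log n$ and
$n-k\sim n$, this body attains both symmetric bounds asymptotically. This proves
\eqref{eq:intro-product}.
\end{remark}

\begin{remark}[Nearly extremal bodies]
The proof of \eqref{eq:median} used only that all one-dimensional marginals satisfy
$\Pp(Y>r')\geq\beta$. Suppose that $K_n\subset\R^n$ are symmetric and isotropic,
and that $M(K_n)\sim M(\sqrt3B_\infty^n)$. Then some one-dimensional marginals of
$\mu_{K_n}$ converge weakly to the uniform law on $[-\sqrt3,\sqrt3]$. Otherwise,
along a subsequence, all marginals would lie in a compact set of laws, each of which
charges $(\sqrt3,\infty)$. We could then take $r'>r>\sqrt3$ with a fixed $\beta>0$.
Since the mean of $\norm G_{K_n}$ exceeds its median by at most $1$,
\eqref{eq:median} would contradict the assumption.
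\end{remark}

\begin{remark}[The problem in a fixed dimension]
It is natural to ask whether the cube, the cross-polytope and the simplex are exact
maximizers in every dimension. We do not prove this. Our argument identifies the
leading terms only, and it gives no explicit rate for the $o(1)$ in
\eqref{eq:intro-M} and \eqref{eq:intro-Mstar}.
\end{remark}

\end{document}
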